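\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}\def\R{\mathbb R}
\def\H{\mathrm H}\def\RG{\mathrm R\Gamma}\def\O{\mathcal O}\def\N{\mathcal N}
\def\bF{\mathbf F}\def\Qtr{\Q^{\mathrm{tr}}}\def\Qcm{\Q^{\mathrm{cm}}}
\def\Ind{\mathrm{Ind}}\def\tr{\operatorname{tr}}\def\rk{\operatorname{rk}}
\def\Gal{\mathrm{Gal}}\def\GL{\mathrm{GL}}\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}
\def\St{\mathrm{St}}\def\WD{\mathrm{WD}}\def\fsp{\mathfrak{sp}}\def\fp{\mathfrak p}

\title[The $2$-parity conjecture]{The $2$-parity conjecture for abelian varieties over number fields}
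\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the $2^\infty$-Selmer rank of an abelian variety over a number field has the parity predicted by its root number. No assumption is made on the reduction, the polarisation, the $2$-torsion or the Tate--Shafarevich group. The same holds for all pure geometric symplectic $2$-adic Galois representations.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over a number field $K$, for instance the Jacobian of a hyperelliptic curve. The Birch--Swinnerton-Dyer Conjecture predicts that $(-1)^{\rk A(K)}$ equals the root number $w(A/K)$, a product of local signs; this is the \emph{parity conjecture}. What descent gives access to is the corank $\rk_p(A/K)$ of the $p^\infty$-Selmer group, and the corresponding prediction for this corank is the \emph{$p$-parity conjecture}. We prove the latter for $p=2$.

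\subsection{Abelian varieties}

\begin{theorem}[see \S\ref{ss:end}]\label{thm:main}
For every abelian variety $A$ over every number field $K$,
\[(-1)^{\rk_2(A/K)}=w(A/K).\]
In particular, the parity conjecture holds for $A/K$ whenever the $2$-primary part of its Tate--Shafarevich group is finite.
\end{theorem}

For curves, this lets one read off the parity of the $2$-Selmer group from reduction types.

\begin{corollary}
Let $X/K$ be a semistable curve of genus $g$, with Jacobian $J$ and dual graphs $\mathcal G_v$. Then, modulo $2$,
\begin{multline*}
\dim\mathrm{Sel}_2(J/K)-\dim J(K)[2]\equiv\#\{\text{deficient places of }X\}\\+g\cdot\#\{v\mid\infty\}+\sum_{v\nmid\infty}\rk\H_1(\mathcal G_v,\Z)^{\mathrm{Frob}}.
\end{multline*}
\begin{proof}
By \cite{PS}, the left side minus the number of deficient places is congruent to $\rk_2(J/K)$. The remaining terms compute $w(J/K)$.
\end{proof}
\end{corollary}

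For elliptic curves, theorem~\ref{thm:main} was known over $\Q$ \cite{Mon}, over totally real fields (through work of the Dokchitsers and Nekov\'a\v r, completed in \cite{GM}), in the presence of a $2$-isogeny, and after a quadratic base change \cite{DD}. In higher dimension it was known under local hypotheses for abelian surfaces with a suitable isogeny \cite{DM} and for hyperelliptic Jacobians after a quadratic base change \cite{Mor}. See \cite{CFKS,DGKM,G2} for related results.

Most of these proofs express the parity of a Selmer rank through Tamagawa numbers, and compare those with root numbers one reduction type at a time. This is what motivates the formulae of Betts \cite{Betts} for Tamagawa numbers in infinite families of reduction types, which were our starting point. The argument below avoids the comparison altogether.

\subsection{Galois representations}

The proof passes through representations that do not come from abelian varieties, and yields the following.

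\begin{theorem}[see \S\ref{ss:end}]\label{thm:general}
Let $V$ be a geometric $2$-adic representation of $G_K$ with a perfect alternating pairing valued in the cyclotomic character. If its Weil--Deligne representations at all finite places are pure of weight $-1$, then $(-1)^{\dim\H^1_f(K,V)}=w(V)$.
\end{theorem}

Theorem~\ref{thm:main} is the case $V=V_2A$.

\subsection{Congruences and automorphic forms}

In \S\ref{s:cong} we show that the failure of parity for $V$ is the product of a sign depending only on the mod $2$ trace of $V$ and a sign depending only on its Weil--Deligne representation at $2$. For odd $p$, congruence results of this type go back to Mazur--Rubin and Nekov\'a\v r; see \cite{BKNO,GJS} for recent ones. Our tools are the Oliver--Taylor logarithm and an asymptotic form of Nakamura's proposed construction of $\varepsilon$-isomorphisms \cite{Na2}, which is based on Colmez's convolution.

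In \S\ref{s:aut} we show that the first sign is trivial on reductions of regular \emph{orthogonal} compatible systems. Modulo $2$ these become symplectic, by Smith theory as in \cite{TV}. We choose a lift with root number $-1$ and Selmer rank at most $1$, and exclude rank $0$ by deforming a non-tempered automorphic form. This last idea is due to Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU}. Over a totally real field their argument is obstructed by units, and we use the multiplicity formula a second time to get around them.

In \S\ref{s:span} we show that these reductions span all mod $2$ traces. Regular systems can be tensored together, so by the Stone--Weierstrass theorem it suffices to separate conjugacy classes. The sign at $2$ is then determined from Hilbert modular forms, in the spirit of \cite{DD}.

\begin{remark}
We use Arthur's endoscopic classification \cite{Ar}, whose remaining inputs are supplied by \cite{AGIKMS,HD}. We make no claim about odd $p$.
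\end{remark}

\section{Parity and congruences}\label{s:cong}

\subsubsection{Conventions}

Put $k=\overline\F_2$. Representations have coefficients in a finite extension $E/\Q_2$, with integers $\O$, which we enlarge freely. We write $\bar Y$ for the semisimplified reduction of $Y$ and $Y^\dagger=Y^\vee(1)$. The cyclotomic character $\mu$ has Hodge--Tate weight $+1$. \emph{Symplectic} means having a perfect alternating pairing into $E(1)$, and $h^i_f=\dim\H^i_f$.

A Weil--Deligne representation is \emph{acyclic} if neither it nor its $\dagger$ has a trivial subrepresentation. A global representation is \emph{admissible} if it is geometric, symplectic, and acyclic at all finite places. Pure representations of weight $-1$ are acyclic. For admissible $V$ over $\Q$ we put
\[w_\infty(V)=(-1)^{\text{sum of the positive weights}},\quad w(V)=\prod_vw_v(V),\quad\delta(V)=(-1)^{h^1_f(V)}w(V).\]
Over other fields these are defined by induction to $\Q$, which agrees with the usual definitions.

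\subsection{The local sign at $2$}

Let $M$ be a $(\varphi,\Gamma)$-module over the Robba ring $\mathcal R$ of $\Q_2$, with variable $X$. Write $\det M=\mathcal R(\delta_M)\otimes L_M$ with $L_M$ a line, and $\Delta(M)=(\det\RG(M))^{-1}$.

\begin{proposition}\label{prop:eps}
There are isomorphisms $\varepsilon(M)\colon L_M\to\Delta(M)$ which
\begin{enumerate}
\item are multiplicative in short exact sequences;
\item vary analytically on framed deformation spaces of representations of $G_{\Q_2}$;
\item satisfy $\langle\varepsilon(M),\varepsilon(M^\dagger)\rangle=c^{\rk M}\delta_M(-1)$ under local duality, for a universal constant $c$.
\end{enumerate}
\begin{proof}
We allow $M$ to vary over a reduced affinoid. Let $\mathcal W$ be the open disc of even characters of $\Gamma$, with a coordinate $Y$ vanishing at the trivial character. By \cite[Theorems 4.4.1, 4.4.8]{KPX} the $\psi$-complex of $M$ is perfect over $\mathcal W$, and its inverse determinant is a line bundle $\mathcal L$ with fibre $\Delta(M)$ at $Y=0$. We only need the cases where the base is a point or an annulus, or $M$ comes from a deformation ring. In each of these, $\mathcal L$ is trivial over every closed subdisc.

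The $\psi$-complex differs from the $\varphi$-complex $[M^{(0,r]}\to M^{(0,r/2]}]$ by $(M^{(0,r/2]})^{\psi=0}$. The $\varphi$-complex is quasi-isomorphic to $[M^{[r/2,r]}\to M^{[r/2,r/2]}]$, whose support in $\mathcal W$ stays away from the boundary. So near the boundary $\mathcal L=\det M^{\psi=0}$, where $M^{\psi=0}$ is a vector bundle of rank $\rk M$ \cite[Theorem 3.1.1]{KPX}.

Fix closed annuli $J\Subset I$ near the boundary of the $X$-disc, with $J$ overlapping $\varphi^{-1}J$. Let $\gamma_m=\exp(2^m)\in\Gamma$, regard $Z_m=\gamma_m-1$ as a function on $\mathcal W$, and put $\mathcal A_m=Z_m^{-1}(J)$. The $\Gamma$-module $M^{\psi=0}$ is induced from the submodule of elements $[x]_m=(1+X)\varphi^m(x)$, and
\[\gamma_m[x]_m=[S_mx]_m,\qquad S_m=(1+X)^{(\exp(2^m)-1)/2^m}\gamma_m.\]
Thus $M^{\psi=0}|_{\mathcal A_m}$ is the pullback of the cokernel of $S_m-1-Z$ on $M^I\widehat\otimes\O(J)$. Since $\Gamma$ acts locally analytically, $S_m-1-X$ has norm $O(|2|^m)$. Now $X-Z$ is split injective with cokernel $M^J$, and this is stable under perturbation. For large $m$ we obtain isomorphisms
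\[a_m\colon Z_m^*M^J\to M^{\psi=0}|_{\mathcal A_m},\qquad a_m(x)=[x]_m+O(|2|^m)\text{ for fixed }x,\]
unique up to $1+O(|2|^m)$. Put $\beta_m=\delta_M(2)^{-m}\det a_m$. Because $[x]_{m+1}=[\varphi x]_m$, we have $\beta_{m+1}(l)/\beta_m(l)=1+O(|2|^m)$ on $\mathcal A_m\cap\mathcal A_{m+1}$, for a generator $l$ of $L_M$.

Choose a generator $e$ of $\mathcal L$ on a disc containing $\mathcal A_m$, and factorise $\beta_m(l)=Y^du_m^-u_m^+e$. Here $u^+_m$ is a unit on the disc and $u_m^-$ is a unit outside it with $u_m^-(\infty)=1$. Define
\[\varepsilon(M)(l)=\lim_m u_m^+(0)e(0).\]
The terms are independent of $e$ and converge uniformly on the base. This gives (1) and (2).

For generic $M=\mathcal R(\delta)$, the element $\beta_m(l)=(1+X)l$ generates $(1-\varphi)M^{\psi=1}$ on all of $\mathcal W$. So $\varepsilon(M)$ is the Coleman trivialisation, for which (3) is the explicit reciprocity law \cite[\S4]{Na1}. By analyticity in $\delta(2)$ and by (1), property (3) holds for all trianguline $M$. Crystalline points are Zariski dense in every framed deformation space \cite{BIP}, so it holds for \'etale $M$. By analyticity it holds for their unramified twists. After enlarging $E$, every $M$ is a successive extension of such twists, by the slope filtration.
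\end{proof}
\end{proposition}

Let $M$ be symplectic of rank $2n$, so that the Pfaffian generates $L_M$. If $\H^0(M)=0$ then $\H^1(M)$ is a quadratic space of dimension $2n$. A Lagrangian $N$ in it defines $o_N\in\Delta(M)$, the wedge of a basis of $N$ and a dual basis, and $o_N=(-1)^{\dim N/(N\cap N')}o_{N'}$. If $M^+\subset M$ is a Lagrangian submodule with $\H^0=\H^2=0$, then proposition~\ref{prop:eps} gives
\[\varepsilon(M)(\mathrm{Pf})=c_n\,\delta_{M^+}(-1)\,o_{\H^1(M^+)}\]
with $c_n$ depending only on $n$. For any symplectic $M$ put $o(M)=\varepsilon(M)(\mathrm{Pf})/c_n$. By (3), it pairs with itself as $o_N$ does.

\begin{definition}
For $M$ symplectic and de Rham with $\WD(M)$ acyclic, define $x(M)=\pm1$ by
\[o(M)=x(M)\,w_2(M)\,w_\infty(M)\,o_{\H^1_f(M)}.\]
\end{definition}

\begin{lemma}\label{lem:x}
\begin{enumerate}
\item If $\WD(M)$ has an acyclic Lagrangian subrepresentation, then $x(M)=1$.
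\item The sign $x(M)$ is multiplicative and depends only on $\WD(M)$.
\item Suppose that $x=1$ on the two-dimensional Steinberg representation $\St$, and on all representations induced from irreducible two-dimensional symplectic Weil representations. Then $x=1$ on all pure representations.
\end{enumerate}
\begin{proof}
(1) Let $M^+$ be the corresponding saturated submodule \cite{Ber}. Let $h_1,\dots,h_n$ be its weights, and suppose $a$ of them are $\leq0$. By acyclicity, $\H^1_f$ of $M^+$, $M$ and $M/M^+$ is $D_{\mathrm{dR}}/\mathrm{Fil}^0$. Hence $\H^1(M^+)\cap\H^1_f(M)=\H^1_f(M^+)$ has codimension $a$ in $\H^1(M^+)$. Also
\[w_2(M)=\det\WD(M^+)(-1)=\delta_{M^+}(-1)(-1)^{\sum h_i}.\]
The weights of $M$ are the $h_i$ and $1-h_i$, so $w_\infty(M)=(-1)^{a+\sum h_i}$. This gives (1).

(2) The ratio $x(M\perp M')/x(M)x(M')$ depends only on the ranks, so it is $1$ by (1). If $\WD(M)\cong\WD(M')$, apply (1) to the diagonal, after negating one of the forms.

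(3) By (1) and (2), we may replace a representation by $N^\perp/N$ when $N$ is isotropic and $N^\perp$ is acyclic. This reduces a pure representation first to a sum of self-dual indecomposables $\tau\otimes\mathrm{Sp}(j)$, and then to a sum of copies of $\St$ and irreducible symplectic Weil representations. Modulo hyperbolic representations, the latter are integral combinations of those in the statement, by Serre's induction theorem \cite{Mar}.
\end{proof}
\end{lemma}

\subsection{Invariance under congruences}

For admissible $V$ over $\Q$ put $\delta^\natural(V)=\delta(V)\,x(V|_{G_{\Q_2}})$.

\begin{theorem}\label{thm:cong}
If $V,V'$ are admissible and $\bar V\cong\bar V'$, then $\delta^\natural(V)=\delta^\natural(V')$.
\end{theorem}

Signs are invisible modulo $2$, so we need congruences modulo $8$. These come from two facts about group rings, proved in appendix~\ref{app:units}.

Let $W=W(k)$, let $\omega$ be the character of $\Q(i)/\Q$, and fix $\nu\colon G_\Q\to W^\times$ with $\nu^2=\mu\omega$. For $G=G_\Q$, $G_{\Q_2}$ or a quotient through which $\omega$ factors, put $K(G)=\varprojlim K_1(W[G/N])$. An element $f\in K(G)$ has a value $f(\rho)=\det\rho(f)$ on each representation $\rho$ over a complete local $W$-algebra. The involution $g\mapsto\omega(g)g^{-1}$ gives $f^\dagger(\rho)=f(\rho^\vee\omega)$; note that $(\rho\nu)^\dagger=\rho^\vee\omega\nu$. We call $f$ \emph{constant} if $f(\rho)$ depends only on $\bar\rho$, and write $\sim$ for equality up to constants.

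\begin{lemma}\label{lem:local}
Let $t\in K(G_{\Q_2})$ satisfy $t^\dagger\sim t$, and let $D$ be a finite quotient of $G_{\Q_2}$. Then $t^m\sim ee^\dagger z$ in $K(D)$ for some odd $m$, some $e\in K(G_{\Q_2})$ and some $z\in D$.
\end{lemma}

\begin{lemma}\label{lem:global}
Let $\rho,\rho'$ be representations of $G_\Q$ with perfect alternating pairings into $\omega$, and with $\bar\rho\cong\bar\rho'$. There is a finite quotient $G_1$ of $G_\Q$ such that $f(\rho)\equiv f(\rho')\bmod8$ whenever $ff^\dagger\sim z$ in $K(G_1)$ for some $z\in G_1$.
\end{lemma}

\begin{proof}[Proof of theorem~\ref{thm:cong}]
Write $V=\rho\nu$ and $V'=\rho'\nu$, and regard elements of $K(G)$ as functions of the twisted representation. Take $G_1$ as in lemma~\ref{lem:global}. Let $S$ consist of $2$ and the primes ramified in $V$, $V'$ or $G_1$.

(1) \emph{Integral generators.} For a representation $T$ of $G_S$, consider the lines
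\[Z(T)=\det\RG_c(\Z[1/S],T),\qquad\Delta_2(T)=\det\RG(\Q_2,T)\otimes\det T,\]
and $\Delta_\ell(T)=\det\RG(\Q_\ell,T)$ for odd $\ell\in S$. For $T=W[G_S/N]\otimes\nu$ the complexes are perfect over the group ring and commute with base change \cite[\S1.6]{FK}. By the Euler characteristic formulae, each line comes from the zero class in $K_0$. It therefore has \emph{integral generators}, unique up to $K(G_S)$. Fix such generators $\zeta$ of $Z$ and $e_2$ of $\Delta_2$, the latter defined for all representations of $G_{\Q_2}$.

For odd $\ell$, the complex $\RG(\Q_\ell,T)$ is the fibre of $1-\mathrm{Frob}$ on the perfect complex $\RG(I_\ell,T)$, which gives an integral generator. Deligne's constant $\varepsilon_0$ lies in $K(G_{\Q_\ell})$; this is the integrality theorem for Galois Gauss sums \cite[Theorem 31]{Fr}, \cite{HW}, in the form of \cite{Kak}. Multiplying by $\varepsilon_0$ and by the determinant of Frobenius on $\RG(I_\ell,T)$, we get an integral generator $e_\ell$ which for acyclic $T$ is the canonical generator times the $\gamma$-factor $\gamma_\ell(T)^{\pm1}$. Recall that $\gamma_\ell(T)\gamma_\ell(T^\dagger)=\det T(-1)$ and $\gamma_\ell(V)=w_\ell(V)$.

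(2) \emph{Duality.} By Poitou--Tate duality, the cone of $\RG_c(T)\to\RG_c(T^\dagger)^\vee[-3]$ is an extension of a complex $C_\infty$ by $\bigoplus_{v\in S}\RG(\Q_v,T)$. For $T$ a group ring as above, $C_\infty$ is the cone of the Gysin map of the real place followed by restriction. By the projection formula this composite is given by a class in $\H^3(\R,\Z_2(1))=\Z/2$, which is non-zero since $C_\infty$ is perfect. Thus $C_\infty=[T\xrightarrow{1-c}T\xrightarrow{1+c}T]$, and we get an integral isomorphism
\begin{equation}\label{eq:PT}
Z(T^\dagger)\otimes Z(T)^{-1}\cong\bigotimes_{v\in S}\Delta_v(T).
\end{equation}
It sends $\zeta(T^\dagger)/\zeta(T)$ to $u(T)\bigotimes e_v(T)$, for some $u\in K(G_S)$.

Put $t(T)=\langle e_2(T),e_2(T^\dagger)\rangle$, so that $t\in K(G_{\Q_2})$ and $t^\dagger\sim t$. Rationally, the triangles for $T$ and $T^\dagger$ are dual to one another \cite[\S5.4]{Nek1}. The real place contributes to \eqref{eq:PT} a rational factor $a^{\dim T^+}b^{\dim T^-}$, and $\dagger$ exchanges the two dimensions. Hence $uu^\dagger t\sim z_0$ for a group element $z_0$, formed from the local symbols of $-1$ and a power of $c$.

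(3) \emph{Symplectic points.} For admissible $V$ the left side of \eqref{eq:PT} is trivial, and $1$ maps to a constant times $(-1)^{h^1_f(V)}o_{\H^1_f}$. Indeed, imposing the local conditions $\H^1_f$ at $2$ and $V^+$ at $\infty$ turns our triangle into the self-duality of the Selmer complex, and the sign in question is its determinant. The Selmer complex has cohomology only in degrees $1$ and $2$. A symmetric duality of this shape has determinant $1$, as it deforms to an acyclic one. Ours is skew, which contributes $(-1)^{h_f^1(V)}$.

Write $o(V)=q(V)e_2(V)$. We conclude that $u(V)/q(V)$ is a constant times $\delta^\natural(V)$.

(4) \emph{Comparison.} After enlarging $E$, the restrictions of $V,V'$ to $G_{\Q_2}$ have self-dual lattices with the same completely reducible symplectic reduction. They are thus points of one symplectic framed deformation ring $(R,\mathfrak m)$, and this ring is a normal domain \cite[Theorem 1.3]{PQ}. We extend scalars to $W$. By proposition~\ref{prop:eps}, $q$ is analytic with $q^2t=\pm1$, so $q\in R^\times$.

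Apply lemma~\ref{lem:local} to a quotient $D$ through which both the map to $G_1$ and the universal representation modulo $\mathfrak m^N$ (twisted by $\nu^{-1}$) factor. Since $\det(z)$ is fixed on symplectic representations, $y=q^me\in R$ satisfies
\[(y-y(V))(y+y(V))\in\mathfrak m^N.\]
In a complete local domain, this forces one factor into an arbitrarily high power of $\mathfrak m$ once $N$ is large (Rees). Evaluating at $V$ shows that it is the first. So $y(V')\equiv y(V)\bmod 8$.

Finally $f=u^me$ satisfies the hypothesis of lemma~\ref{lem:global}, and $(u/q)^m=f/y$. Hence $\delta^\natural(V)\equiv\delta^\natural(V')\bmod8$.
\end{proof}

\begin{definition}
By a \emph{function} on a profinite group we mean a locally constant $k$-valued class function on its elements of odd (supernatural) order, invariant under inversion. An element is \emph{real} if it is conjugate to its inverse. Let $\N$ be the span of the functions $\tr\bar V$ on $G_\Q$, for admissible $V$ with $\delta^\natural(V)=1$.
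\end{definition}

\begin{corollary}\label{cor:N}
The space $\N$ contains every function vanishing on real elements. If $V$ is admissible and $\tr\bar V\in\N$, then $\delta^\natural(V)=1$.
\begin{proof}
Let $Y$ be the second Tate twist of an Artin representation. Then $h^1_f(Y)-h^1_f(Y^\dagger)=\dim Y^-$ by Poitou--Tate duality, and $w(Y\oplus Y^\dagger)=\det Y(c)$ by reciprocity. With lemma~\ref{lem:x}, this gives $\delta^\natural(Y\oplus Y^\dagger)=1$. By Brauer lifting, $\N$ contains $\tr(X+X^\vee)$ for every mod $2$ representation $X$, and these span the functions vanishing on real elements.

Traces of irreducibles are linearly independent. So a relation $\tr\bar V=\sum c_i\tr\bar V_i$ may be taken with $c_i\in\F_2$, and then says that $\bar V+\sum c_i\bar V_i=2X=X+X^\vee$. Now apply theorem~\ref{thm:cong}.
\end{proof}
\end{corollary}

\section{Parity for automorphic residual representations}\label{s:aut}

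Let $F$ be totally real of degree $d$. A \emph{system} over $F(i)$ is a pure, regular, totally odd polarised weakly compatible system in the sense of \cite{BLGGT}, with a chosen $2$-adic member, normalised so that $Y^c\cong Y^\vee$ or $Y^c\cong Y^\dagger$. It is \emph{orthogonal} if it is of the first kind and its members preserve symmetric forms. It is \emph{symplectic} if it is of the second kind and its members are symplectic.

\begin{theorem}\label{thm:aut}
Let $U$ be an orthogonal system over $F(i)$ whose weights at each embedding are non-zero, with no two consecutive. Then $\Ind_F^\Q\tr\bar U\in\N$.
\end{theorem}

\subsection{Automorphic input}\label{ss:input}

Let $G$ be a definite special orthogonal group in $2n+1$ variables, split above $2$. We record weights as infinitesimal characters $k_{\tau,1}>\dots>k_{\tau,n}>0$ in $\frac12+\Z$, and call them \emph{spaced} if these numbers and their differences exceed $1$. We use the following results.

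\begin{enumerate}
\item[(A1)] An automorphic representation $\Pi$ of $G$ of spaced weight transfers to a sum of distinct symplectic cuspidal representations \cite{Ar,Is}. It is tempered, and has a pure symplectic Galois representation $V_\Pi$ of weights $\frac12\pm k_{\tau,j}$, with local--global compatibility at all finite places \cite{BC2,Ca}.
\item[(A2)] Arthur's multiplicity formula holds for definite special orthogonal groups (odd or even) that are quasi-split at all finite places \cite{Ta1}. At a real place, the character of the component group alternates in sign along the ordered weights. In the odd case it is $-1$ on the smallest weight.
\item[(A3)] The eigenvarieties of $G$ are equidimensional, locally finite surjective over weight space, and carry Galois pseudocharacters. \emph{Very regular} points accumulate at each point of algebraic weight, densely in each component. These are classical points, unramified above $2$, whose weight gaps are large compared to their normalised slopes \cite{Loe,Ta2}. The triangulations at these points spread to a dense open subset, and every point is trianguline with the expected parameters up to algebraic characters \cite[\S6.3]{KPX}.
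\item[(A4)] A system is a direct sum of systems which become cuspidal automorphic over a CM extension, Galois over any given subfield over which the base is Galois. The system of a polarisable regular algebraic cuspidal representation has an irreducible member \cite[Theorems 2.1, 1.7]{PT}.
\end{enumerate}

We will prove the following.

\begin{proposition}\label{prop:cusp}
Let $U$ be attached to an orthogonal cuspidal representation of $\GL_{2m}$ over $F$, with weights as in theorem~\ref{thm:aut}. There is an admissible $V$ over $F$, pure and crystalline above $2$, with $\delta(V)=1$ and with $\bar V$ the sum of $\bar U$ and trivial representations.
\end{proposition}

\begin{proof}[Deduction of theorem~\ref{thm:aut}]
By Solomon's induction theorem, the trivial character of a finite group is an integral combination of characters induced from trivial characters of solvable subgroups. By (A4) and solvable descent, we may therefore assume that $U$ is a sum of cuspidal systems $U_j$.

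If $U_j\not\cong U_j^\vee$, then $U_j\oplus U_j^\vee$ comes from $F$ by automorphic induction. Otherwise $U_j\cong U_j^c$ descends to $F$, with trivial multiplier by \cite{BC2}. So proposition~\ref{prop:cusp} applies to each piece. For the resulting $V$, lemma~\ref{lem:x}(1) gives $x(\Ind V)=1$.
\end{proof}

\subsection{From orthogonal to symplectic}

\begin{lemma}\label{lem:smith}
There are a group $G$ as above with $n\equiv3\bmod4$, and an odd place $v_0$ where $G$ is not split, such that $\bar U\oplus1^{2n-2m}$ occurs on an eigenvariety of $G$ whose level at $v_0$ is a special maximal compact subgroup.
\begin{proof}
Add to $U$ the induction of a residually trivial anticyclotomic character of a CM quadratic extension, chosen so that the sum is regular with non-trivial determinant. There is a definite quadratic space $L_0$ with this discriminant which is quasi-split at all finite places. The multiplicity formula for the sum on $\SO(L_0)$ is a single sign condition. By (A2) we can meet it, by moving one weight of the character past a weight of $U$ if necessary.

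Choose a definite $L_1$ of odd dimension such that $G=\SO(L_0\perp L_1)$ has $n\equiv3\bmod 4$ and is non-split at exactly two finite places $v_0,v_1$. We take these odd, with $L_0$ split there and our form unramified. The involution $z=(-1,1)\in G(F)$ has centraliser $Z\cong\mathrm O(L_0)\times\SO(L_1)$. Take a neat level $\mathcal K$ normalised by $z$ and special at $v_0$, and let $X_G$, $X_Z$ be the finite double coset spaces.

The map $X_Z\to X_G^z$ is injective: if $h'=\gamma h\kappa$, then the commutator of $\gamma$ and $z$ is a rational element of a conjugate of $\mathcal K$, hence trivial. At a good place $v$, the $z$-fixed points of $G(F_v)/\mathcal K_v$ are those coming from $Z(F_v)$, and the other cosets come in pairs. Therefore
\[k[X_Z]\hookrightarrow k[X_G^z]=\widehat\H^0(\langle z\rangle,k[X_G])\]
is equivariant for restriction of Hecke operators from $G$ to $Z$.

If $L_0$ is split at $v$, this restriction is the identity on Satake transforms, by the same pairing on the unipotent radical and because $q_v\equiv1$. Take our form on $\mathrm O(L_0)$ times the constant function on $\SO(L_1)$. It gives an eigensystem on $k[X_G]$ with the Frobenius polynomials of $\bar U\oplus1^{2n-2m}$ at these places, and these determine the Brauer character.

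A pro-$2$ group has fixed vectors on any smooth mod $2$ representation. So the eigensystem occurs at pro-$2$ Iwahori level above $2$, and lifts to a form of finite slope. The weight of this form is a limit of algebraic weights.
\end{proof}
\end{lemma}

\subsection{Choosing a lift}

A \emph{lift} now means a $V_\Pi$ with the above reduction, for $\Pi$ on $G$ of spaced weight and unramified above $2$.

\begin{lemma}\label{lem:dense}
Some very regular point of the above eigenvariety gives a lift with Zariski dense image in $\mathrm{GSp}_{2n}$.
\begin{proof}
We change refinements, as in \cite{BC2,Ta2}. Fix $v\mid2$. The refinement indexes both the Frobenius eigenvalues and the weights at $v$ by $\{\pm1,\dots,\pm n\}$.

At a very regular point, a subrepresentation whose eigenvalues are indexed by $I$ has weights indexed by $I$. Indeed, non-criticality bounds its weights one by one by those indexed by $I$. By weak admissibility the two sums differ by a bounded amount, and the gaps are large. The same then holds for subquotients.

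Take such a point and permute its refinement at $v$ by a Coxeter element, which acts as a $2n$-cycle. Suppose the local pseudocharacter were reducible on a component through the new point. A proper factor would have a fixed index set $I$ at a dense set of very regular points. By (A3) it would then have weights and eigenvalues indexed by $I$ at the new point. So $I$ would be stable under the $2n$-cycle, which is absurd.

We thus find a Zariski dense set of very regular points irreducible at $v$. They stay irreducible over finite extensions, since their eigenvalues have distinct valuations. Up to conjugacy, $\Sp_{2n}$ has finitely many proper connected irreducible subgroups, all of rank $<n$. By Sen's theorem, weights off finitely many hyperplanes exclude them.
\end{proof}
\end{lemma}

Let $\eta$ be the non-trivial unramified quadratic character at $v_0$. Call a lift $V$ \emph{good} if
\begin{itemize}
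\item its image is Zariski dense;
\item its Frobenius eigenvalues at each $v\mid2$ are distinct;
\item at $v_0$ it is the sum of $\eta\St$ and an unramified representation; and
\item $w(V)=-1$.
\end{itemize}
Good lifts exist. The lift of lemma~\ref{lem:dense} is spherical and tempered at $v_0$, so it is the sum of $\St$ and an unramified representation there. A quadratic twist, trivial above $2$, replaces $\St$ by $\eta\St$. A further twist, trivial above $2$ and at the bad places and non-trivial at exactly one real place, multiplies $w$ by $(-1)^n=-1$.

For a good lift, the adjoint Selmer group $\H^1_f(F,\fsp(V))$ vanishes \cite{NT}. By purity, $\H^1=\H^1_f$ at odd places for each of $V$, $V(-1)$ and $\fsp(V)$.

\begin{proposition}\label{prop:small}
Some good lift has $h^1_f(V)\leq1$ and $h^1_f(V(-1))=0$.
\begin{proof}
Choose a good $V$ for which $r=h^1_f(Y)$ is minimal, where $Y=V\oplus V(-1)$. Fix its weight and a neat level, using at $v_0$ the special subgroup with the character $\eta$ of the spinor norm. Let $S$ be the set of bad places and places above $2$.

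Take $\gamma\in G_{F(\mu_{2^\infty})}$ with $V(\gamma)$ regular semisimple, and a cocharacter $H$ of its centraliser. Choose places $v_N$ with $q_{v_N}\equiv1\bmod2^{N+1}$ whose Frobenius elements tend to $\gamma$. We take limits along an ultrafilter and invert $2$, as in \cite{NT,Sw}. A \emph{limit class} is a sequence of classes on $G_{S\cup\{v_N\}}$, with bounded denominators, defined modulo powers of $2$ that tend to infinity.

(1) \emph{A first-order deformation.} The cocharacter $H$ defines a map from the Iwahori subgroup at $v_N$ to $\Z/2^N$. This gives a module $M_N$ of automorphic forms, free over $\O[\Z/2^N]$. Let $\mathbf M$ be the limit of the $M_N\otimes\O[\epsilon]/2^N$, where a generator acts as $1+\epsilon$ and $\epsilon^2=0$. It is free over $E[\epsilon]$.

On $\mathbf M/\epsilon$ acts the Iwahori--Hecke algebra at $q=1$, and the spherical vectors form the finite-dimensional space of forms of the original level. Once the discriminant of Frobenius is inverted, this algebra is a matrix algebra in which the spherical idempotent is full. Hence the eigensystem of $V$, with an ordering of the eigenvalues of $V(\gamma)$, cuts out a non-zero free summand of $\mathbf M$ of finite rank. All Hecke operators act on it by scalars modulo $\epsilon$.

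The normalised trace on this summand is therefore a ring homomorphism $\lambda$ from the limit of the Hecke algebras to $E[\epsilon]$. It yields a limit deformation $V_\epsilon$ of $V$. By local--global compatibility, a tame generator $\tau$ at $v_N$ acts as $1+\epsilon H$.

(2) \emph{Selmer classes deform.} There is a sequence of Hecke operators $a_N$, with non-zero limit at $V$, which vanish at every eigenform of $M_N$ with reduction $\bar V$ that is not good. Take the product of:
\begin{itemize}
\item a discriminant witnessing the irreducibility of $\mathrm{Sym}^2$;
\item the discriminants of the Satake parameters above $2$;
\item the product $\prod_{i\neq j}(\alpha_i-q\alpha_j)$ over the Frobenius eigenvalues at $v_N$;
\item for odd $v\in S$, a polynomial in local traces detecting the inertial type and $w_v$. It exists because $w_v$ is the value of the $\gamma$-factor, a rational function for each inertial type.
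\end{itemize}

All these eigenforms, and their cocycles, factor through a quotient of $G_{S\cup\{v_N\}}$ with generators $\gamma_1,\dots,\gamma_s$, where $s$ is independent of $N$. Consider all relations $\sum b_j(\gamma_j-1)=0$, with $b_j$ in the completed group ring, that hold in every representation crystalline above $2$ with weights in a fixed large range. By \cite{Liu}, the kernel of the matrix $(Y_x(b_j))$ is the space of Selmer cocycles of the eigenform $x$. For good $x$ it has dimension at least $r+4n$.

The direct sum of $2n$ copies of this matrix can be written with entries in the Hecke algebra, namely traces of $gb_jg'$ on $V$ and $V(-1)$, with $g,g'$ running through elements that give a basis of $\mathrm{End}(V)$. Every minor of size greater than its rank at $V$ is then killed by $a_N$, and so by $\lambda$. Thus the limit matrix for $Y_\epsilon$ has constant rank. No new classes appear modulo $\epsilon$, as $V(\gamma)$ has no eigenvalue $1$. So every class in $\H^1_f(F,Y)$ lifts to a limit class for $Y_\epsilon$, crystalline above $2$.

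(3) \emph{Reciprocity.} Suppose the proposition fails for $V$. Then there are $c_1\in\H^1_f(V(j))$ and $c_2\in\H^1_f(V(-j))$, where either $j=0$ and they are independent, or $j=-1$ and they are non-zero. Here we use $h^1_f(V(1))=h^1_f(V(-1))$, from the Euler characteristic formula.

The class $c_1$ gives a Galois action on $\fp=V(j)\rtimes\fsp$, and an exact sequence
\[0\to\fsp(1)\to\fp^\dagger\to V(-j)\to0.\]
As $\H^1_f(\fsp)=0$, the class $c_2$ lifts to some $b\in\H^1_f(F,\fp^\dagger)$. By (2), the pair $(V,c_1)$ deforms, giving a limit class $\Xi$ for $\fp$. Its value $\Xi(\tau)$ is the unique $\gamma$-invariant lift $\widetilde H$ of $H$. The local invariants of $\Xi\cup b$ vanish at $S$, so the one at $v_N$ vanishes too:
\[\langle\widetilde H,b(\gamma)\rangle=0\quad\text{for all }\gamma\text{ and }H.\]

Now consider the Zariski closure of the image of $G_F$ under $(V,c_1,b)$. Its unipotent radical surjects onto $V(j)\oplus V(-j)$, and so contains $\fsp(1)$, which is spanned by commutators. The image of $G_{F(\mu_{2^\infty})}$ is dense in the derived group. So $b(\gamma)$ can be varied in the $\fsp(1)$ direction, a contradiction.
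\end{proof}
\end{proposition}

\subsection{The non-tempered point}

The next result shows that the lift just found has $h^1_f(V)=1$ and hence $\delta(V)=1$. This proves proposition~\ref{prop:cusp}.

\begin{proposition}
No good lift has $\H^1_f(F,V)=\H^1_f(F,V(-1))=0$.
\begin{proof}
Suppose $V$ is one, attached to the cuspidal representation $\pi$ of $\GL_{2n}$. Let $G'$ be the definite special orthogonal group in $2n+3\equiv1\bmod8$ variables that is split at all finite places.

(1) \emph{An automorphic representation.} Consider the Arthur parameter $\psi=\pi\boxplus[2]$, and let $s$ be $-1$ on $[2]$ and $+1$ on $\pi$. Then $\varepsilon_\psi(s)=w(V)=-1$. By (A2), the real places contribute $(-1)^d$ at $s$.

At finite $v$ take $\Pi_v$ to be the Langlands quotient of $|\cdot|^{1/2}\rtimes\pi_v^{\mathrm{gen}}$, which has trivial character. If $d$ is even, we make a different choice at $v_0$. The packet of $\eta\St\boxplus[2]$ on $\SO_5$ contains a supercuspidal representation $\theta$ with $\langle s,\theta\rangle=-1$. Its $L$-parameter is $\eta\St\oplus\St$, with sign $-1$ on both summands \cite{Sch}. We take for $\Pi_{v_0}$ a constituent of the corresponding unitary induction from $\GL_1^{n-1}\times\SO_5$.

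In both cases $\prod_v\langle s,\Pi_v\rangle=-1$, so $\Pi$ is automorphic. Its Galois representation is $V\oplus1\oplus\mu$.

(2) \emph{A family.} Above $2$, refine $\Pi$ so that its first $n$ parameters $\delta_1,\dots,\delta_n$ give a non-critical refinement of $V$. This is possible because the eigenvalues are distinct. At the odd bad places where $\Pi_v$ is the Langlands quotient, adjoin the operator that computes the $\GL_1$-exponent on the Jacquet module, and select the exponent $|\cdot|^{-1/2}$ (compare \cite{Mun}). If $d$ is even, impose the Bernstein component of $\Pi_{v_0}$. We get a point $x$ of an eigenvariety. We work on a small neighbourhood of $x$ in an irreducible component, passing to finite covers as needed.

(3) \emph{The family splits.} Let $T_1$ be the generically irreducible factor of the pseudocharacter whose specialisation contains $V$, and suppose $T_1(x)\neq V$. Restrict to a general smooth curve through $x$. There is a lattice whose reduction $\Lambda$ has $V$ as its only irreducible quotient. So $\Lambda$ has as a quotient a non-split extension of $V$ by some $\chi\in\{1,\mu\}$.

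Let $v\mid2$. By semicontinuity there is a non-zero map $\mathcal R(\delta_1)\to D_{\mathrm{rig}}(\Lambda)$. The Frobenius eigenvalues of $1$ and $\mu$ differ from those of $V$. Hence this map projects isomorphically onto the first step of the triangulation of $V$, and in particular is saturated. We may pass to the quotient along the curve and repeat. After $n$ steps, we find that the extension splits over the Lagrangian submodule of $D_{\mathrm{rig}}(V)$ with weights $\geq2$.

Its class is therefore crystalline above $2$, and so is a non-zero element of $\H^1_f(F,V^\vee\otimes\chi)$. But $V^\vee\otimes\chi$ is $V(-1)$ or $V$. So in fact the family is $V_y\oplus\sigma_y$, with $V_x=V$ and $\sigma_x=1\oplus\mu$.

(4) \emph{The $V_y$ are automorphic.} The $V_y$ form a trianguline symplectic deformation of $V$. Non-critical trianguline deformations of constant weight are crystalline \cite[\S2.5]{BC}, \cite{Na3}, and $\H^1_f(\fsp)=0$. So such a deformation is determined by its weight. The eigenvariety of $G$ supplies one for every nearby weight. Hence for very regular $y$ near $x$, the representation $V_y$ is attached to a cuspidal $\pi_y$, and has Zariski dense image.

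(5) \emph{The point $y$ is endoscopic.} The transfer of $\Pi_y$ is either $\pi_y\boxplus\sigma$ or cuspidal; suppose the latter. Consider the monodromy groups of the sum of the systems of $\Pi_y$ and $\pi_y$. Their maximal tori and weights do not depend on the coefficient prime (Serre). At the prime $2$ we see that $\Pi_y$ has monodromy of full rank in $\mathrm{GSp}_{2n+2}$, and that the weights of $\pi_y$ are a proper subset of its weights.

By (A4), some member of the system of $\Pi_y$ is irreducible. There, having full rank, the normaliser of the torus permutes the weights transitively. But it preserves the subset, a contradiction.

(6) \emph{Signs.} The multiplicity formula for $\pi_y\boxplus\sigma$ says $\prod_v\langle s,\Pi_{y,v}\rangle=+1$. We show that each factor is the same as for $\Pi$, contradicting (1). This is clear at real places and at unramified places.

Let $v$ be an odd bad place. Purity of $V$ at $v$ says that powers of the monodromy operator give isomorphisms between certain sums of generalised Frobenius eigenspaces. This is an open condition. Since $V_y$ is also pure, each eigenvalue of $V_y$ has the same weight as the nearby eigenvalue of $V$.

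Suppose that $\Pi_v$ is the Langlands quotient. Inertia acts unipotently on $\sigma_y$, and $\Pi_{y,v}$ has an exponent $2$-adically close to $|\cdot|^{-1/2}$. If $\sigma_y$ were Steinberg at $v$, this exponent would have real part $-\frac12$, whether it came from $V_y$ or from $\sigma_y$. Casselman's temperedness criterion forbids this. So $\sigma_y$ is unramified at $v$, and $\langle s,\Pi_{y,v}\rangle=1$.

Suppose that $v=v_0$ and $d$ is even. Then $V_y$ is again the sum of $\eta\St$ and an unramified representation. The supercuspidal support forces $\sigma_y=\St$, with $\Pi_{y,v}$ contained in a unitary induction from $\theta$. So $\langle s,\Pi_{y,v}\rangle=-1$.
\end{proof}
\end{proposition}

\section{Spanning the residual traces}\label{s:span}

\begin{theorem}\label{thm:span}
Every function $\phi$ on $G_\Q$ with $\phi(1)=0$ lies in $\N$.
\end{theorem}

We first construct systems with prescribed reductions. Let $\Qtr$ be the field of totally real numbers and $\Qcm=\Qtr(i)$. A system over an infinite field means one defined over a number field inside it.

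\subsection{Hypergeometric systems}

We use hypergeometric families as in \cite{BLGHT}; see \cite[Ch.~8]{Katz} and \cite[\S2]{PT}. Let $\beta$ be a set of non-trivial $m$th roots of unity, with $m$ odd. There is a compatible family of local systems of rank $\#\beta$ on $\mathbb P^1\setminus\{0,1,\infty\}$ over $\Q(\mu_m)$. Its monodromy is a regular unipotent $A$ at $0$, a pseudoreflection at $1$, and an element $B$ with eigenvalues $\beta$ at $\infty$. Normalise it so that Galois acts trivially on the invariant line at $0$.

By rigidity it is conjugate self-dual. If $\beta=\beta^{-1}$, it is symplectic and descends to $\Q(\mu_m)^+$. Its fibres at totally real $t$ are systems after a Tate twist, and are Steinberg at the places above $2$ where $t$ has positive valuation. Modulo $2$, the elements $A$ and $B$ are companion matrices with coprime characteristic polynomials, and so generate an absolutely irreducible group.

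\begin{lemma}\label{lem:dwork}
Let $F$ be totally real.
\begin{enumerate}
\item Let $\bar Y$ be a conjugate self-dual mod $2$ representation of $G_{F(i)}$, absolutely irreducible of odd rank $n\geq3$. After a totally real base change, it is the reduction of a hypergeometric fibre that is Steinberg at all places above $2$.
\item Let $\bar Y$ be a mod $2$ representation of $G_F$ preserving a non-degenerate quadratic form, and free over each complex conjugation. After a totally real base change, it is the reduction of a symplectic system, up to trivial constituents.
\end{enumerate}
\begin{proof}
Let $\bar Y$ be defined over $\F_q$ with $q\geq4$. In each case we show that the cover parametrising isomorphisms between $\bar Y$ and the mod $2$ fibres is geometrically connected and has points at all real places. Moret-Bailly's theorem \cite{MB} then gives a totally real point, as close to $t=0$ above $2$ as we like.

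(1) Let $\beta$ be the Frobenius orbit of a generator of $\F_{q^n}^\times$. The geometric monodromy group contains a Singer cycle and a pseudoreflection, so it is $\GL_n(q)$ \cite{Kan2}. By our normalisation, so is the arithmetic one over $\Q(\mu_m)$. Complex conjugations on both sides are given by symmetric forms of odd rank, and these are all equivalent.

(2) Add quadratic planes on which $G_F$ acts through $\Gal(F(i)/F)$ by a reflection. We can thus arrange that $\bar Y$ takes values in $\mathrm O^-_{2n}(q)$, with $n\geq3$ odd. Let $\beta$ be the Frobenius orbit of an element of order $q^n+1$. As $A$ and $B$ have coprime orders, the geometric monodromy group is generated by transvections. It is therefore $\mathrm O^-_{2n}(q)$ or $\Sp_{2n}(q)$ \cite{Kan1}. Being self-normalising in $\Sp_{2n}(k)$, it is also the arithmetic group.

The complex conjugations on the two sides of $t=0$ have product $A$, so one of them has $\rk(c-1)=n$. The same rank occurs for $\bar Y$, and involutions of a given odd rank are conjugate \cite{AS}.
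\end{proof}
\end{lemma}

\subsection{Lifting monomial representations}

The base change in lemma~\ref{lem:dwork} loses information about elements that act non-trivially on $\Qtr$. We recover it with a lifting theorem for a special class of representations.

\begin{definition}
An open subgroup $U\subset G_F$ is \emph{odd-connected} if its index $n$ is odd and any coset can be carried to any other by an element of $G_{\Qcm}$ acting with odd order. For such a $U$ and a class $\theta\in\H^1(U,k^\times(\omega))$, put
\[\bar Y_\theta=\Ind_{U\cap\ker\omega}^{G_{F(i)}}\theta.\]
This is conjugate self-dual. We call it \emph{ample} if, for some prime $\ell_0>n+2$, the image of $G_{\Qcm}$ contains the group $D$ of diagonal matrices of determinant $1$ with entries in $\mu_{\ell_0}$.
\end{definition}

\begin{proposition}\label{prop:lift}
Let $F\subset\bF\subset\Qtr$, with $\Gal(\Qtr/\bF)$ procyclic of odd order. Then every ample $\bar Y$ is the reduction of a system over $\bF(i)$.
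\begin{proof}
We use the method of Khare--Wintenberger, with the Taylor--Wiles--Kisin argument for unitary groups at the prime $2$ \cite{CHT,Th}. The image of $\bar Y$ need not be adequate, so we construct the Taylor--Wiles primes directly. We may assume $n\geq3$. Ampleness is preserved by every totally real base change.

(1) \emph{A deformation problem.} Decomposition groups inject into $\Gal(\Qtr/\Q)$. After enlarging $F$ inside $\bF$, the ramified places and the places above $2$ split in $F(i)$, and $\bar Y$ is a sum of characters at each. Fix parallel weights with large gaps. Above $2$, impose the potentially crystalline component of a diagonal lift with these weights. At the other bad places, impose the component of the Teichm\"uller lift. Impose no condition at the real places, nor at one auxiliary split place $v_1$ with regular semisimple Frobenius. Let $R$ be the resulting deformation ring.

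Lifts at a real place are symmetric matrices. They are unobstructed, and each real place contributes $-n(n-1)/2$ to the Greenberg--Wiles formula. Also $h^0(F,\mathrm{ad})=1$. So over the local rings, the framed ring has
\begin{equation}\label{eq:count}
n^2-1+h^\perp+a-\tfrac12dn(n-1)
\end{equation}
generators. Here $h^\perp$ is the dimension of the dual Selmer group, and $a=h^2(F_{v_1},\mathrm{ad})$ is the contribution of $v_1$. There are at most $h^\perp+a-1$ relations, because $\H^2(F_{v_1},\mathrm{ad})$ surjects onto $\H^0(F,\mathrm{ad})^\vee$. It follows that $\dim R\geq1$.

(2) \emph{Residual automorphy.} By lemma~\ref{lem:dwork} and (A4), $\bar Y$ is automorphic over a totally real Galois extension $F'/F$. The lift is Steinberg above $2$, hence ordinary. By Hida theory we move it to the chosen weights \cite{Ge}. After a solvable base change, we replace its Iwahori types at odd places by congruent regular characters of $2$-power order.

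After a further solvable base change, this lift and all points of $R$ are unramified outside $2$, and $\bar Y$ is trivial above $2$. There they all lie on the unique crystalline ordinary component \cite[\S3.4]{Ge}. Let $R'$ be the corresponding deformation ring over $F'$.

(3) \emph{Taylor--Wiles primes.} We use split primes with $q\equiv1\bmod2^N$ at which Frobenius has a simple eigenvalue $\alpha$, as in \cite{CHT}. Let $e_\alpha$ be the projector, and let $G_\infty=G_{F'(\mu_{2^\infty})}$. Suppose that a dual Selmer class $b$ cannot be killed. Then $\tr(e_\alpha b(\sigma))=0$ for all $\sigma\in G_\infty$ and all simple eigenvalues $\alpha$.

Multiplying $\sigma$ by an element of $D$, we can make the eigenvalues on any chosen odd cycle simple. By odd-connectedness, each matrix entry is therefore non-zero in some $e_\alpha$. The span of the values of $b$ on $G_\infty\cap\ker\bar Y$ is orthogonal to all $e_\alpha$. It is $D$-stable, so it is spanned by matrix units and diagonal matrices, and hence is zero.

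Thus $b|_{G_\infty}$ is inflated from the image of $G_\infty$. There only the diagonal part of $\mathrm{ad}$ has cohomology, and by Shapiro's lemma $b$ is a homomorphism on the stabiliser of a line. Its values are of the form $\tr(e_\alpha b(\sigma))$, so $b|_{G_\infty}=0$.

So $b$ lies in the two-dimensional space $\H^1(F'(\mu_{2^\infty})/F',k)$. The class of $\omega$ is excluded at the real places, since $n$ is odd. We can therefore arrange $h^\perp=1$.

(4) \emph{Patching.} With a set $Q$ of such primes, \eqref{eq:count} holds with $a=\#Q$. Suppose there are $b_2$ places above $2$. The patched ring is then a quotient of a domain of dimension $1+(b_2+1)n^2+\#Q$. This is also the dimension of the ring of diamond and framing variables. Stabilisers have bounded order, so the modules of forms are free over the diamond operators once these are taken in a quotient of bounded index. The patched module therefore has full support. Hence $R'$ is finite over $\O$ and all its points are automorphic.

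Now $R$ is finite over $R'$ and has dimension at least $1$, so it has a point of characteristic $0$. This point is automorphic over $F'$. It descends to $F'\cap\bF$, over which $F'$ is cyclic.
\end{proof}
\end{proposition}

There are enough ample representations, in the following sense. The proof is in appendix~\ref{app:monomial}.

\begin{lemma}\label{lem:ample}
Let $g,g'\in G_F$ have odd order, with $g\neq1$. If they have the same eigenvalues on $\bar Y\oplus\bar Y^\vee$ for every ample $\bar Y$, then $g'$ is conjugate to $g^{\pm1}$.
\end{lemma}

\subsection{Separating conjugacy classes}

Fix $\bF\subset\Qtr$ with $\Gal(\Qtr/\bF)$ prosolvable. Below, $\bF'$ and $\bF''$ denote finite totally real extensions of $\bF$.

\begin{definition}
Suppose $\sqrt2\in\bF'$. A function on $G_{\bF'}$ is \emph{basic} if it is one of:
\begin{itemize}
\item $\tr\bar Y$, for a symplectic system $Y$ over $\bF'(i)$;
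\item $\tr\bigwedge^r\bar Y$, for a system $Y$ over $\bF'(i)$ of rank $2r$ and weight $0$, with $\det\bar Y=1$.
\end{itemize}
A \emph{monomial} on $G_{\bF''}$ is a product of tensor inductions of basic functions. Let $\mathcal B$ be the span of the functions on $G_\bF$ induced from monomials, and $\mathcal I$ the span of those induced from non-empty monomials. By Mackey's formula, $\mathcal B$ is an algebra and $\mathcal I$ is an ideal.
\end{definition}

\begin{lemma}\label{lem:square}
The square of a non-empty monomial is $\tr\bar U$ for a system $U$ as in theorem~\ref{thm:aut}.
\begin{proof}
By (A4) and solvable descent, the systems $Y$ involved are sums of cuspidal ones, over number fields of even degree. Transfer the summands to definite unitary groups \cite{KMSW} or, after descent or induction as in \S\ref{ss:input}, to definite odd orthogonal groups.

On a definite group, a mod $2$ eigensystem occurs in every weight at sufficiently deep level. It also occurs with every central character of the right infinity type and reduction. So we may change the weights of each $Y$ independently at all real places. In the second case we keep their sum zero and arrange $\det Y=1$, so that $\bigwedge^rY$ is self-dual.

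Take two independent copies of each factor, and form the product of their tensor inductions. After a Tate twist, it is pure, polarised and orthogonal. Its weights are distinct non-zero linear forms in the weights of the factors. A general choice of these gives $U$.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop:separate}
The algebra $\mathcal B$ separates the conjugacy classes of real elements of odd order in $G_\bF$. The functions in $\mathcal I$ have no common zero among these classes, other than $1$.
\begin{proof}
Let $f_1,\dots,f_a$ be basic functions on $G_{\bF'}$, and put $f_{a+1}=f_{a+2}=f_{a+3}=1$. Consider
\[P(g)=\prod_C\sum_if_i\bigl(s_C^{-1}g^{\#C}s_C\bigr)X_i^{\#C},\]
where $C$ runs over the cycles of $g$ on $G_\bF/G_{\bF'}$, with $s_C\in C$. This is the trace of a graded tensor induction. So its coefficients lie in $\mathcal B$, and those involving $X_1,\dots,X_a$ lie in $\mathcal I$. Its factors are irreducible, since $\#C$ is odd. So $P(g)$ determines the cycle lengths together with the values of the $f_i$ on them.

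Let $g\neq1$ and $g'$ be real of odd order, and suppose $\mathcal B$ does not separate them. We show that they are conjugate, and that some basic function is non-zero at $g$.

\emph{Case 1: $g$ fixes $\Qtr$.} Then so does $g'$, by the cycle lengths. Suppose they are not conjugate. Choose a number field $F\subset\bF$ and a finite quotient of $G_F$ in which $g$ is conjugate to neither $g'$ nor $1$, and commutes with no complex conjugation. This is possible because complex conjugations are self-centralising.

Let $P_0$ be a Sylow $2$-subgroup of the centraliser of $g$. Induce the characters of $\langle g\rangle$ from $\langle g\rangle\times P_0$. These representations preserve quadratic forms, as $g$ is real. They are free over complex conjugations, as the fixed field is totally complex. Their traces span the indicator function of the class of $g$. By lemma~\ref{lem:dwork}(2), these traces are basic over a Galois extension $\bF'$. So $P(g)\neq P(g')$, a contradiction. Taking $g'=1$ in this construction gives a basic function that is non-zero at $g$.

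\emph{Case 2: $g$ does not fix $\Qtr$.} Let $\bF_g\subset\Qtr$ be its fixed field. It contains $\Q^{\mathrm{ab}}\cap\R$, since $g$ is real of odd order, so it has cohomological dimension at most $1$ at odd primes. Hence $\Gal(\Qtr/\bF_g)$ has a quotient $\Z_\ell$ with $\ell$ odd.

Using an element that inverts $g$, we get dihedral extensions of number fields in $\bF_g$, all totally real, in which $g$ has arbitrarily large order. The corresponding mod $2$ representations $\bar\sigma$ come from Hilbert modular forms, by Serre's trick \cite[\S5.1]{Al}. After a residually trivial twist, they are reductions of systems of weight $0$. Let $\xi^{\pm1}$ be the eigenvalues of $\bar\sigma(g)$.

Let $\bar Y$ be ample of rank $n$. By proposition~\ref{prop:lift}, the trace of $\bigwedge^{2n}\bigl((\bar Y\oplus\bar Y^\vee)\otimes\bar\sigma\bigr)$ is basic over a subfield of $\bF_g$; we first change weights, as in lemma~\ref{lem:square}, to make the product regular. Its value at $g$ is
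\[\sum_{j=0}^{2n}e_j(g)^2\xi^{2j-2n},\]
where the $e_j(g)$ are the coefficients of the palindromic characteristic polynomial of $g$ on $\bar Y\oplus\bar Y^\vee$. For $\bar Y=1$ this is $(\xi+\xi^{-1})^2\neq0$.

By the factorisation of $P$ and compactness, we may conjugate $g'$ so that it fixes $\bF_g$ and agrees with $g$ on all these functions. Taking $\bar Y=1$ shows that $\bar\sigma(g')$ also has eigenvalues $\xi^{\pm1}$. As $\xi$ takes infinitely many values, $e_j(g)=e_j(g')$ for all $j$ and all $\bar Y$. Now apply lemma~\ref{lem:ample} over each number field in $\bF$.
\end{proof}
\end{proposition}

\begin{proof}[Proof of theorem~\ref{thm:span}]
Suppose $\phi\notin\N$. Exhaust $\Qtr$ by finite Galois extensions $L_j$. By Solomon's theorem we can choose $F_1\subset F_2\subset\cdots$, with $L_j/F_j$ solvable and $\Ind_{F_j}^\Q(\phi|_{G_{F_j}})\notin\N$. Let $\bF$ be their union.

By proposition~\ref{prop:separate} and the Stone--Weierstrass theorem, $\sqrt\phi$ agrees with an element of $\mathcal I$ on the real elements of $G_\bF$. Squaring is additive. So by lemma~\ref{lem:square}, $\phi|_{G_\bF}$ is a combination of functions $\Ind\tr\bar U$ and a function vanishing on real elements. This relation already holds over some $F_j$. That contradicts theorem~\ref{thm:aut} and corollary~\ref{cor:N}.
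\end{proof}

\subsection{Proof of theorems~\ref{thm:main} and~\ref{thm:general}}\label{ss:end}

By theorem~\ref{thm:span} and corollary~\ref{cor:N}, every admissible $V$ over $\Q$ satisfies
\[\delta(V)=x(V|_{G_{\Q_2}}).\]
By lemma~\ref{lem:x}, it remains to find one $V$ with $\delta(V)=1$ for each local representation in part (3) of that lemma. For $\St$, take an elliptic curve over $\Q$ with split multiplicative reduction at $2$ \cite{Mon}.

An irreducible two-dimensional symplectic Weil representation of a $2$-adic field $L$ is a combination of monomial ones, by the induction theorem already used. So consider one induced from a conjugate-symplectic character. Choose a totally real $F$ with $F\otimes\Q_2=L$, and extend the character to a conjugate-symplectic Hecke character of a CM quadratic extension, of infinity type $z/|z|$. It defines a Hilbert modular form of parallel weight $2$ and trivial character, supercuspidal above $2$.

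By \cite{FH}, some quadratic twist of this form, trivial above $2$, has analytic rank one over an auxiliary CM extension different from its CM field. By the Gross--Zagier formula \cite{YZZ} and Kolyvagin's method \cite{Nek2}, its Selmer rank equals its analytic rank, at every prime. So $\delta=1$ for this twist. Hence $x=1$ on all pure representations, and $\delta(V)=1$ for all pure $V$.\qed

\appendix

\section{Units in group rings with involution}\label{app:units}

Here we prove lemmas~\ref{lem:local} and~\ref{lem:global}. Let $G$ be finite. By Solomon's theorem, $m\cdot1=\sum n_H\Ind_H^G1$ with $m$ odd, where each $H=C\rtimes P$ has $C$ cyclic of odd order and $P$ a $2$-group. Thus
\[f(\rho)^m=\prod_Hf_H(\rho|_H)^{n_H},\qquad f_H(\tau)=f(\Ind\,\tau).\]
Moreover $K(H)=\prod_\chi K(Q_\chi)$, where $\chi$ runs over the $P$-orbits of characters of $C$ and $Q_\chi\subset P$ is the stabiliser. The $\chi$-factor is evaluated on the $\chi$-eigenspace $\rho_\chi$.

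For factors that $\dagger$ exchanges in pairs, both lemmas are immediate. The others have $\chi^h=\chi^{-1}$ for some $h\in P$, where we take $h=1$ if $\chi=1$. Put $Q=Q_\chi$. On it the involution is $g\mapsto\omega(g)g'$, with $g'=h^{-1}g^{-1}h$. In this appendix, call $g\in Q$ \emph{symmetric} if $g'$ is conjugate to $g$ in $Q$.

We have $SK_1(W[Q])=0$, and the integral logarithm
\[\Gamma=(1-\tfrac12\Phi)\log\colon K(Q)\to W[\text{classes of }Q],\qquad\Phi(a[g])=\mathrm{Frob}(a)[g^2],\]
is surjective, with kernel the product of $Q^{\mathrm{ab}}$ and roots of unity \cite[Chs.~6--8]{Ol}, \cite{IV}. In the group ring of a large cyclic $2$-group, choose units $F_a$ with $\Gamma(F_a)=a[\text{generator}]$. Then $\Gamma(F_a(g))=a[g]$ for all $g\in Q$.

\begin{lemma}\label{lem:structure}
\begin{enumerate}
\item If $t^\dagger\sim t$ in $K(Q)$, then $t\sim vv^\dagger z\prod F_a(g)$, with the $g$ symmetric and $z=z'$ in $Q^{\mathrm{ab}}$.
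\item If $ff^\dagger\sim z_0\in Q^{\mathrm{ab}}$, then $f\sim(v/v^\dagger)ze$ with $zz'=z_0$. Here $e$ is a product of terms $F_a(g_1)/F_a(g_2)$ with $g_1^2$ conjugate to $g_2^2$, and of terms $F_a(g)$ with $g^2=1$. All these elements are symmetric with $\omega=-1$.
\end{enumerate}
\begin{proof}
Write $\Gamma(f)=y=y_++y_-$ according to the value of $\omega$. Since squares have $\omega=1$, we have $\Gamma(f^\dagger)=y^\dagger+\Phi(y_-)^\dagger$. Note that $[g]^\dagger=\omega(g)[g]$ for symmetric $g$, and that $\dagger$ exchanges the other classes in pairs.

(1) Take $y=\Gamma(t)$. Then $y_-=y_-^\dagger$ has the form $b+b^\dagger$. Dividing by some $vv^\dagger$, we may assume $y_-=0$. Then $y_+=y_+^\dagger$, and we may likewise assume it is supported on symmetric classes. The corresponding $F_a(g)$ are fixed by $\dagger$, and what remains lies in $\ker\Gamma$.

(2) Now $y_-+y_-^\dagger=0$ and $y_++y_+^\dagger+\Phi(y_-)^\dagger\in W[1]$. Dividing by some $v/v^\dagger$, we may assume that $y_-$ is supported on symmetric classes, and we may change its coefficients by even numbers. The second equation shows that $\Phi(y_-)$ is even away from $[1]$. So we can arrange that $\Phi(y_-)\in W[1]$, and then that $y_+\in W[1]$. This gives the factorisation.

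For symmetric $g$ with $\omega(g)=-1$, the element $F_a(g)F_a(g)^\dagger=F_a(g)F_a(-g)$ is a polynomial in $g^2$. So $ee^\dagger\sim1$, and $zz'=z_0$.
\end{proof}
\end{lemma}

\begin{proof}[Proof of lemma~\ref{lem:local}]
The group $G_{\Q_2}$ has no non-trivial real pro-$2$ element. Such an element would lie in a non-abelian solvable pro-$2$ group on two generators. But a finitely generated pro-$2$ subgroup has index divisible by $2^\infty$, hence cohomological dimension at most $1$, and so is free. By compactness, we may work in a quotient $G$ so deep that its real $2$-elements die in $D$. The factors $F_a(g)$ in lemma~\ref{lem:structure}(1) then become constant in $K(D)$.

Consider the term $z$ for $\chi\neq1$. It satisfies $zz^h=1$. If it survives in $D$, the images of $CQ\subset\langle CQ,h\rangle$ define a quadratic extension of local fields. By class field theory, each $h$-invariant character of finite order of the larger field has the form $\psi\psi^h$. Take $G$ deep enough that the finitely many $\psi$ needed factor through it. Then the image of $z$ is killed by all invariant characters. So it has the form $yy'\sim yy^\dagger$.

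For $\chi=1$ we have $z^2=1$ in $P^{\mathrm{ab}}$. The term $\det(z\mid\rho^C)$ differs from $\det(z\mid\rho)$ by terms of the kinds already treated. Multiplying over all $H$ gives the lemma.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lem:global}]
Choose self-dual lattices, and a finite quotient $G_0$ through which $\omega$ and both lattices modulo $2^5$ factor. We work in a deeper quotient $G_1$, specified below. Applying lemma~\ref{lem:structure}(2) to its maximal abelian $2$-quotient shows that $z\sim1$. So we may apply the same lemma to each factor, with $z_0=1$. The terms $v/v^\dagger$ take the value $1$ on self-dual representations.

Let $g$ be symmetric with $\omega(g)=-1$. Its characteristic polynomial on $\rho_\chi$ is invariant under $X\mapsto-X$, so it is $b(X^2)$ modulo $2^4$, with $b$ monic. That of $g^2$ is then $b^2$, which determines $b$ modulo $8$. So $e(\rho_\chi)\equiv e(\rho'_\chi)\bmod8$.

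It remains to treat $\theta(z)$, where $\theta=\det\rho_\chi/\det\rho_\chi'$ and $z=z^h$. If $\chi=1$, both spaces are symplectic and $\theta=1$. Otherwise consider the perfect pairing $\langle x,hy\rangle$ on $\rho_\chi$. It shows that $\theta\theta^h=1$, and that $\det(h^2\mid\rho_\chi)=(-\omega(h))^{\rk\rho_\chi}$, so $\theta(h^2)=1$.

Hence each complex character of the image of $\theta$ defines a dihedral projective representation of the Galois group of a number field determined by $G_0$. By Tate's lifting theorem, that character has the form $\psi/\psi^h$. Take $G_1$ deep enough that the finitely many $\psi$ needed factor through it. Then $\theta(z)=1$.

So $f(\rho)^m\equiv f(\rho')^m\bmod8$. As $m$ is odd and $\bar\rho\cong\bar\rho'$, the lemma follows.
\end{proof}

\section{Constructing ample representations}\label{app:monomial}

\begin{lemma}\label{lem:shrink}
Let $\varphi\colon G_F\to B$ be a homomorphism to a finite group, $P\subset B$ a normal $\ell$-subgroup, and $\Sigma\subset G_F$ a finite set. There is a homomorphism congruent to $\varphi$ modulo $P$, equal to $\varphi$ on $\Sigma$, and with image containing $P$.
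\begin{proof}
Let $B_0$ be the image of $\varphi$. Let $\mathcal F(m)$ be the free pro-$\ell$ $B_0$-operator group on $m$ generators, truncated at the $\ell$-class of $P$. By Shafarevich's theorem \cite[9.6.7]{NSW}, $\varphi$ lifts to a surjection onto $\mathcal F(m)\rtimes B_0$, for every $m$.

Apply Shafarevich's shrinking lemma \cite[9.6.2]{NSW} to the successive layers of the $\ell$-central series. For $m$ large, it gives an equivariant surjection $\mathcal F(m)\to P$ that kills the $\mathcal F(m)$-components of the elements of $\Sigma$. Now compose with $P\rtimes B_0\to B$.
\end{proof}
\end{lemma}

\begin{lemma}\label{lem:step}
Let $g,g'\in G_F$ have odd order. Let $U$ be odd-connected, let $U_*\subset U\cap\ker\omega$ be open and contain $g$, and let $\chi\colon U_*\to C$ be a character, where $C\subset k^\times$ is a finite $\ell$-group. Then there are an odd-connected $U'\subset U$ containing $g$ and a class $\theta\in\H^1(U',C(\omega))$ such that:
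\begin{itemize}
\item $\theta(g)=\chi(g)$;
\item if $\gamma\in U'$ is conjugate to $g'$ and $\theta(\gamma)\neq1$, then there is $u\in U$ with $u^{-1}\gamma u\in U_*$ and $\theta(\gamma)=\chi(u^{-1}\gamma u)^{\omega(u)}$.
\end{itemize}
\begin{proof}
Choose an $A_5$-extension of $F$ that is not totally real and is disjoint from all the data. Let $I\subset\F_\ell[A_5]$ be the augmentation ideal. Put $X=U/U_*$ and $A=\F_\ell[X]\otimes I$.

The character $\chi$ induces a cocycle of $U$ with values in $C(\omega)^X$. Pull it back to the set of vectors $[x]\otimes i$ with $i\neq0$, and extend it trivially to the rest of $A$. This gives a homomorphism from $U$ to $C^A\rtimes(A\rtimes\bar U)$ with no translation part, where $\bar U$ is a finite quotient of $U$. Induce it to a homomorphism from $G_F$ to the wreath product. Then modify it by lemma~\ref{lem:shrink}, with $P=(C^A\rtimes A)^{G_F/U}$ and $\Sigma=\{g,g'\}$.

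Now $G_F$ acts transitively on a union of $[G_F:U]$ copies of $A$. Let $U'$ be the stabiliser of a $g$-fixed vector $[U_*]\otimes i$, and let $\theta$ be the $C$-component there. The elements $g$ and $g'$ act as they did before the modification, which gives the two listed properties.

The image of $G_{\Qcm}$ is normal and covers $A_5$, and $I$ has no coinvariants. So this image contains all translations of all the copies of $A$. We can move between copies by an element of odd order, and then translate. So $U'$ is odd-connected.
\end{proof}
\end{lemma}

\begin{proof}[Proof of lemma~\ref{lem:ample}]
Let $\Gamma$ be a finite quotient of $G_F$ through which $\omega$ factors, and in which $g\neq1$. Let $U_*$ be the preimage of $\langle g\rangle$. Let $\chi_1,\dots,\chi_r$ be the primary components of a faithful character of $\langle g\rangle\subset\Gamma$.

Starting from $U_0=G_F$, construct $(U_j,\theta_j)$ by applying lemma~\ref{lem:step} to $U_{j-1}$, to $\chi_j$, and to the subgroup of $U_{j-1}\cap U_*$ on which $\theta_i=\chi_i$ for all $i<j$. Write $\theta=(\theta_1,\dots,\theta_r)$ on $U_r$. Suppose $\gamma\in U_r$ is conjugate to $g'$ and $\theta(\gamma)=\theta(g)^{\pm1}$. By the last step, $\gamma$ is conjugate to an element of $U_*$ on which $(\chi_i)$ takes the value $(\chi_i(g))^{\pm1}$. So $g'$ is conjugate to $g^{\pm1}$ in $\Gamma$.

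It remains to find such a $\gamma$. Apply lemma~\ref{lem:shrink} once more, with $P=\mu_{\ell_0}^{G_F/U_r}$ for a large prime $\ell_0$. This gives a class $\theta_0$ that is invisible to $g$ and $g'$, such that the representations attached to $\theta_0\theta_1^{a_1}\cdots\theta_r^{a_r}$ are all ample. Here the group $D$ arises from commutators of $P$ with $G_{\Qcm}$.

By hypothesis, the Brauer characters of the corresponding $\bar Y\oplus\bar Y^\vee$ agree at $g$ and $g'$, for all $(a_i)$. By Fourier inversion, $g'$ has a fixed point on $G_F/U_r$ at which $\theta$ takes the value $\theta(g)^{\pm1}$.
\end{proof}

\end{document}
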